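\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\osc}{osc}

\title[]{Carleson's Theorem for Orthogonal Polynomials on the Unit Circle and the Real Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a measure on the unit circle or a compactly supported measure on the real line. We prove that the orthogonal polynomial expansion of every function in $L^2(\mu)$ converges at Lebesgue almost every point where the orthonormal polynomials are bounded. On the circle, the expansion is taken in Laurent polynomials. We also show that this covers almost every point of each arc or interval on which the logarithm of the weight is integrable. In particular, Carleson's theorem holds for every measure in the Szeg\H{o} class and for a wide class of perturbations of periodic recursion coefficients.
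\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\mu$ be a probability measure on the unit circle $\bbT$ with infinite support, and let $w$ be the density of its absolutely continuous part with respect to normalized arclength. The orthonormal polynomials $\{\varphi_n\}_{n\geq0}$ and the Verblunsky coefficients $\{\alpha_n\}_{n\geq0}$ are linked by the Szeg\H{o} recursion
\[
r_n\varphi_{n+1}(z)=z\varphi_n(z)-\bar\alpha_n\varphi_n^*(z),\qquad r_n=\sqrt{1-|\alpha_n|^2},
\]
where $\varphi_n^*(z)=z^n\overline{\varphi_n(1/\bar z)}$. Replacing each $\alpha_n$ by $-\alpha_n$ gives the second kind polynomials $\psi_n$. The Christoffel--Darboux kernel is $K_n(z,\xi)=\sum_{j\leq n}\varphi_j(z)\overline{\varphi_j(\xi)}$.

The behavior of $K_n$ near the diagonal is by now well understood. Simanek \cite{Simanek} found its scaling limits for periodic Verblunsky coefficients, and for the corresponding measures multiplied by a positive continuous function. Eichinger, Luki\'c, and Simanek \cite{ELS} proved bulk universality at almost every point where $w>0$. Much less is known about the original task of this kernel, which is to sum orthogonal expansions. For $g\in L^2(\mu)$ let
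\[
S_ng(z)=\int(\xi/z)^nK_{2n}(z,\xi)g(\xi)\,d\mu(\xi)
\]
be the orthogonal projection of $g$ onto the span of $z^{-n},\ldots,z^n$. When $\mu$ is arclength, this is the Fourier partial sum, and Carleson's theorem \cite{Carleson} says that $S_ng\to g$ almost everywhere. We ask for which measures this remains true.

For smooth weights, equiconvergence theorems reduce the question to Carleson's theorem (see \cite[Chapter XIII]{Szego}). For general measures, the Menshov--Rademacher theorem requires $\sum|c_n|^2\log^2n<\infty$ of the coefficients of $g$. One logarithm can be removed on an interval where the polynomials and the weight are uniformly bounded (see \cite{Alexits}). Under Szeg\H{o}'s condition $\log w\in L^1$, the work of M\'at\'e, Nevai, and Totik \cite{MN,MNT} yields Ces\`aro summability. As far as we know, convergence for all $g\in L^2(\mu)$ has been open even for positive continuous weights.

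Our main result, Theorem \ref{main}, states that $S_ng\to g$ almost everywhere on
\[
\cS(\mu):=\Big\{z\in\bbT:\sup_n|\varphi_n(z)|<\infty\Big\},
\]
with no further hypothesis on $\mu$. Theorem \ref{szego} then gives convergence almost everywhere on every arc where $\log w$ is integrable. Both statements carry over to the real line. Here and below, ``almost everywhere'' refers to Lebesgue measure.

We collect the tools that we need. For $a,a'\in\bbD$ let
\[
\Lambda_a(v)=\frac{a+v}{1+\bar av},\qquad \rho(a,a')=|\Lambda_{-a}(a')|,\qquad d_H=\operatorname{artanh}\rho .
\]
Both $\rho$ and $d_H$ are M\"obius invariant metrics on $\bbD$. We write $|E|$ for the normalized arclength of $E\subseteq\bbT$ and $\omega(z,E)$ for its harmonic measure at $z$. The Schur function $f=f_0$ of $\mu$ and its iterates are determined by
\[
\frac{1+zf(z)}{1-zf(z)}=\int\frac{\xi+z}{\xi-z}\,d\mu(\xi),\qquad f_n(z)=\Lambda_{\alpha_n}(zf_{n+1}(z)).
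\]
Khrushchev's formula \cite{Khr} states that almost everywhere on $\bbT$
\begin{equation}\label{khr}
w|\varphi_n|^2=\frac{1-|f_n|^2}{|1-zf_n\varphi_n/\varphi_n^*|^2}.
\end{equation}
Rakhmanov's lemma \cite[Theorem 4.3.4]{OPUC1} states that $\sup_n|\alpha_n|<1$ unless $w=0$ almost everywhere. Finally, the measures $|\varphi_n|^{-2}d\theta/2\pi$ converge weakly to $\mu$ \cite[Theorem 1.7.8]{OPUC1}. Hence $w\geq K^{-2}$ almost everywhere on any closed set on which a subsequence of $|\varphi_n|$ is bounded by $K$. In particular, $w>0$ almost everywhere on $\cS(\mu)$.

In the next section we prove an estimate for families of martingales along a Brownian path. We apply it to the tails of an expansion in Section \ref{expansions} and to the Schur iterates in Section \ref{szegosec}. Section \ref{simple} contains applications.

\section{Cuts Along a Brownian Path}\label{cuts}

Let $B$ be planar Brownian motion started at $z_0\in\bbD$, let $(\cF_t)$ be its augmented filtration, let $T$ be its exit time from $\bbD$, and let $x=B_T$. A \textit{holomorphic martingale} is a bounded process equal to a constant plus a stochastic integral against $dB$ (see \cite{Durrett,Var}). This class is preserved by stopping and, by It\^o's formula, by bounded analytic functions of one or several variables. After a stopping time $\sigma$, those functions may depend on $\cF_\sigma$-measurable parameters. All $(\cF_t)$-martingales have continuous versions. If $h$ is bounded and analytic in $\bbD$, then $h(B_t)$ tends almost surely to the nontangential boundary value $h(x)$ as $t\to T$.

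Fix an integer $M$. A family of \textit{cuts} consists of stopping times $\sigma_0,\ldots,\sigma_M$ with values in $[0,T)\cup\{\infty\}$. For $\sigma_m\leq t<T$ define
\[
y_m(t)=(1-|B_{\sigma_m}|)\Big(1-\max_{\sigma_m\leq t'\leq t}\rho(B_{t'},B_{\sigma_m})\Big).
\]
This function is nonincreasing, and the triangle inequality for $d_H$ gives
\begin{equation}\label{ybound}
y_m(t)\leq2(1-|B_t|).
\end{equation}
We say that $m$ \textit{$A$-covers} $n$ at time $t$ if $m\geq n$, $\sigma_m\leq t$, and $(m-n)y_m(t)\leq A$. Once this holds, it holds at all later times. Let $\theta_n(A)$ be the first time at which some index $A$-covers $n$, or $T$ if there is no such time. Then $\theta_n(A)\leq\sigma_n$, and by \eqref{ybound}
\begin{equation}\label{far}
|B_t|^{m-n}\leq e^{-A/2}\qquad\text{if }m>n\text{ and }\sigma_m\leq t<\theta_n(A).
\end{equation}

Our cuts will always be chosen by the following \textit{selection rule}. We are given numbers $\gamma,A>0$ and stopping times $s$ and $\kappa\leq T$. For each $n$ we are also given a continuous adapted process $V_n$ whose definition involves only $\sigma_{n+1},\ldots,\sigma_M$. Working downward from $n=M$, we let $\sigma_n$ be the first $t\in[s,\kappa)$ at which $V_n(t)\geq\gamma^2$ and no $m>n$ $A$-covers $n$. If there is no such $t$, we set $\sigma_n=\infty$. Thus
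\begin{equation}\label{rule}
V_n(\sigma_n)\geq\gamma^2\ \text{ if }\sigma_n<\infty,\qquad V_n(t)<\gamma^2\ \text{ if }s\leq t<\theta_n(A)\wedge\kappa.
\end{equation}

Let $s_k$ be the first time at which $\rho(B_t,z_0)=1-8^{-k}$, so that $s_0=0$ and $s_k\uparrow T$. Both of our main results rest on the following theorem.

\begin{theorem}\label{chain}
There are absolute constants $C_1,C_2$ with the following property. Let $\Gamma\geq8$ and $\lambda,\eta,\epsilon>0$ satisfy $\lambda/\Gamma\leq\eta\leq\lambda/(C_1\log\Gamma)$, and set
\[
\eta_k=2^{-k}\eta,\qquad A_k=8^k\Gamma .
\]
For each level $k\geq0$, suppose we have cuts $\sigma_n^k\geq s_k$, a stopping time $\kappa_k\leq T$, and continuous adapted processes $X_0^k,\ldots,X_M^k$ in a metric space with metric $d$. Write $\theta_n^k(A)$ for the covering times of these cuts and put $\theta_n^k=\theta_n^k(A_k)$. Assume:
\begin{itemize}
\item[i)] $\sum_n\bbP(\sigma_n^k<\infty)\leq4^k\epsilon$.
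\item[ii)] For every stopping time $\tau$, on the event $\{s_k\leq\tau<\theta_n^k\wedge\kappa_k\}$,
\[
\bbP\Big(\sup_{\tau\leq t\leq\kappa_k}d(X_n^k(t),X_n^k(\tau))\geq\eta_k/2\ \Big|\ \cF_\tau\Big)\leq\tfrac14.
\]
\end{itemize}
Let $N\in\{0,\ldots,M\}$ be a Borel function of $x$. Let $\Omega$ be an event on which $\kappa_k=T$ for all $k$, and on which there are continuous functions $D_0,\ldots,D_M:[0,T]\to[0,\infty)$ such that:
\begin{itemize}
\item[iii)] $|D_n(t)-D_n(t')|\leq d(X_n^k(t),X_n^k(t'))+2\eta_k$ for all $n,k$ and all $t,t'\leq\theta_n^k$.
\item[iv)] $D_N(0)>\lambda$, and $D_n(T)=0$ for all $n$.
\item[v)] If $N\leq m\leq M$, $\Gamma(m-N)|B_t-x|\leq1$, and $\min\{D_N(t),D_m(t)\}\leq\lambda$, then
\[
|D_N(t)-D_m(t)|\leq\Gamma\lambda(m-N)|B_t-x|.
\]
\end{itemize}
Then $\bbP(\Omega)\leq C_2\epsilon+1/\Gamma$.
\end{theorem}

\noindent\textit{Remark.} The plan of the proof goes back to Carleson \cite{Carleson} (see also \cite{LT} and, for a nonlinear dyadic model, \cite{MTT}). One selects few frequencies at each level, discards an exceptional set for each, and follows an arbitrary frequency through the levels. The advantage of the Brownian setting is that the counting bound (i) will come from a telescoping sum.

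\begin{proof}
Let $\osc(X;I)$ be the diameter of $X(I)$. Applying (ii) at the successive times at which $X_n^k$ has moved by $\eta_k/2$ shows that, for every stopping time $\tau\geq s_k$ and every integer $j\geq1$,
\begin{equation}\label{JN}
\bbP\big(\osc(X_n^k;[\tau,\theta_n^k\wedge\kappa_k])>j\eta_k\mid\cF_\tau\big)\leq4^{-j}.
\end{equation}
Let $j_k$ be the least integer with $4^{-j_k}\leq A_{k+1}^{-9}$, and put $\lambda_k=(j_k+2)\eta_k$. Since $j_k=O((k+1)\log\Gamma)$, we can fix $C_1$ so that
\begin{equation}\label{budget}
\sum_{k\geq0}(3\lambda_k+2\eta_k)\leq\lambda/2.
\end{equation}
Call $n$ \textit{$k$-wild} on an interval $I$ if $\osc(X_n^k;I\cap[0,\theta_n^k\wedge\kappa_k])>j_k\eta_k$. On $\Omega$, if $I\subseteq[0,\theta_n^k]$ and $n$ is not $k$-wild on $I$, then $D_n$ varies by at most $\lambda_k$ on $I$, by (iii).

\smallskip
\textit{Step 1: Exceptional events.} First we discard the event that some $\sigma_n^0$ is finite, which has probability at most $\epsilon$.

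Next we discard the event that $N$ is $k$-wild on $[s_k,s_{k+1}]$ for some $k$. For a fixed index $n$, being $k$-wild on this interval is an $\cF_{s_{k+1}}$-measurable event of probability at most $A_{k+1}^{-9}$. Given $\cF_{s_{k+1}}$, the law of $x$ has density at most $2\cdot8^{k+1}$ with respect to its unconditional law. Intersecting with $\{N=n\}$ and summing over $n$ and $k$, we find that the discarded event has probability at most $\sum_k2\cdot8^{k+1}A_{k+1}^{-9}\leq1/\Gamma$.

Now fix $k$ and $m$, put $\sigma=\sigma_m^{k+1}$, and condition on $\cF_\sigma$ on the event $\{\sigma<\infty\}$. Set
\[
L=A_{k+1},\qquad\delta=L^{-7},\qquad z'=B_\sigma,\qquad W_t=\Lambda_{-z'}(B_t),\qquad\xi=W_T.
\]
For $t\geq\sigma$, the process $W$ is a time-changed Brownian motion started at $0$. For $0<s\leq1$ let $\tau(s)$ be the first $t\geq\sigma$ with $|W_t|=1-s$. When $N\leq m$, put $\ell=m-N$ and
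\[
s=\min\Big\{1,\frac{2L}{\ell(1-|z'|)}\Big\},
\]
with $s=1$ if $\ell=0$. Then $\tau(s)$ is the first time at which $m$ $2A_{k+1}$-covers $N$ at level $k+1$. We discard the following events:
\begin{itemize}
\item[(a)] $m$ is $k$-wild on $[\sigma,T]$;
\item[(b)] $|1+\bar z'\xi|<1/L$;
\item[(c)] $N\leq m$, and for $s'=s$ or $s'=\delta s$ we have $|W_t-\xi|>Ls'$ at some $t\geq\tau(s')$;
\item[(d)] $N\leq m$, $|W_{\tau(s)}-\xi|\leq Ls$, and $N$ is $k$-wild on $[\tau(s),\tau(\delta s)]$.
\end{itemize}
Each of them has conditional probability $O(1/L)$. For (a) this is \eqref{JN}, and for (b) it holds because $\xi$ is uniformly distributed.

Consider (c) with $s'$ fixed. Comparison with a half-plane shows that a Brownian motion at distance $s'$ from $\bbT$ moves by $Ls'/2$ before it exits with probability $O(1/L)$. The event in (c) is invariant under rotations of $W$, so it is independent of $\xi$. The bound therefore persists when $s'$ is a function of $\xi$ taking finitely many values.

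For (d), fix $n\leq m$. Let $E_n$ be the set of values of $\xi$ for which $N=n$, let $s$ be the corresponding number, and let $G_n\in\cF_{\tau(\delta s)}$ be the event that $n$ is $k$-wild on $[\tau(s),\tau(\delta s)]$. The Poisson kernel at $W_{\tau(\delta s)}$ is at most $2/(\delta s)$. Hence the conditional probability of (d) together with $\{N=n\}$ is at most
\[
\frac{2}{\delta s}\int_{E_n}\bbP\big(G_n,\ |W_{\tau(s)}-\xi'|\leq Ls\mid\cF_\sigma\big)\,\frac{|d\xi'|}{2\pi}\leq\frac{2}{\delta s}\cdot L^{-9}\cdot CLs\cdot|E_n|.
\]
Here we used \eqref{JN} at time $\tau(s)$ and the uniform distribution of $W_{\tau(s)}$ on its circle. Summing over $n$ gives $O(1/L)$.

By (i), the events (a)--(d) for all $m$ and $k$ have total probability $O(\sum_k4^{k+1}\epsilon/A_{k+1})=O(\epsilon)$. It remains to show that no path in $\Omega$ avoids all of the discarded events.

\smallskip
\textit{Step 2: Passing through the levels.} Suppose there is such a path, and let
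\[
t_k=\min_{l\leq k}\theta_N^l(2A_l).
\]
Then $T=t_0\geq t_1\geq\cdots$ and $t_k\leq\theta_N^k$. We prove by induction that
\begin{equation}\label{step}
D_N(t_{k+1})\leq D_N(t_k)+2\lambda_k+2\eta_k.
\end{equation}
By (iv), \eqref{budget}, and the previous steps, we may assume $D_N(t_k)\leq\lambda/2$. We may also assume $t_{k+1}<t_k$. Then, in the notation above, $t_{k+1}=\tau(s)$ for some cut $m\geq N$ of level $k+1$.

Put $\tau'=\tau(\delta s)$. Since (c) and (d) fail, $D_N$ varies by at most $\lambda_k$ on $[t_{k+1},\tau'\wedge t_k]$. This proves \eqref{step} if $\tau'\geq t_k$, so suppose $\tau'<t_k$. For $t\geq\tau'$, the failure of (b) and (c) gives $|1+\bar z'W_t|\geq1/(2L)$, and so
\begin{equation}\label{close}
\ell|B_t-x|=\frac{\ell|W_t-\xi|(1-|z'|^2)}{|1+\bar z'W_t||1+\bar z'\xi|}\leq4L^3\delta\,\ell s(1-|z'|)\leq8L^{-3}.
\end{equation}
Thus at these times $\Gamma\ell|B_t-x|\leq1$, and the right side in (v) is at most $8\Gamma\lambda L^{-3}\leq\lambda L^{-2}\leq\eta_k$.

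We claim that $\theta_m^k\geq t_k$. Otherwise some cut $m'\geq m$ of level $k$ would $A_k$-cover $m$ at a time $t\in[\tau',t_k)$. By \eqref{ybound} and \eqref{close},
\[
(m'-N)y_{m'}(t)\leq A_k+2\ell(1-|B_t|)\leq2A_k,
\]
which contradicts $t<t_k$. Since (a) fails, it follows that $D_m$ varies by at most $\lambda_k$ on $[\tau',t_k]$.

Now (v) at time $t_k$ gives $D_m(t_k)\leq D_N(t_k)+\eta_k$. Hence $D_m(\tau')\leq D_N(t_k)+\eta_k+\lambda_k\leq\lambda$. Applying (v) at time $\tau'$ gives $D_N(\tau')\leq D_N(t_k)+2\eta_k+\lambda_k$, and \eqref{step} follows.

Let $t_\infty=\lim t_k$. The intervals $[s_k,s_{k+1}\wedge t_\infty]$ cover $[0,t_\infty)$, and $D_N$ varies by at most $\lambda_k$ on the $k$th of them. Together with \eqref{step} and \eqref{budget}, this gives $D_N(0)\leq\lambda/2$, contrary to (iv).
\end{proof}

\section{Convergence of Expansions}\label{expansions}

We can now state our main result.

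\begin{theorem}\label{main}
Let $\mu$ be any probability measure on $\bbT$ with infinite support.
\begin{itemize}
\item[i)] If $\sum|c_n|^2<\infty$, then $\sum_nc_ne^{-in\theta/2}\varphi_n(e^{i\theta})$ converges for almost every $\theta$ with $e^{i\theta}\in\cS(\mu)$.
\item[ii)] If $g\in L^2(\mu)$, then $S_ng\to g$ almost everywhere on $\cS(\mu)$.
\end{itemize}
\end{theorem}

\noindent\textit{Remark.} When $\mu$ is arclength, this is Carleson's theorem. We do not use that theorem in the proof.

\smallskip

\noindent\textit{Remark.} The factor $e^{-in\theta/2}$ cannot be omitted. Denisov \cite{Den} constructed a measure with $\log w\in L^1(\bbT)$ for which $\sum\overline{\varphi_n(0)}\varphi_n$ fails to converge almost everywhere, although its coefficients are square summable (see also \cite[Section 1]{BN}). By Theorem \ref{szego} below, $\cS(\mu)$ has full measure in that example.

\smallskip

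To avoid square roots, we evaluate the polynomials at $z^2$. For $z\in\bbT$ put $u_n(z)=z^{-n}\varphi_n(z^2)$. The Szeg\H{o} recursion becomes
\begin{equation}\label{urec}
r_nu_{n+1}=zu_n-\bar\alpha_n\overline{zu_n}.
\end{equation}
This is a real-linear recursion on $\bbC=\bbR^2$. Let $\cT_n(z)$ be the map that sends an arbitrary initial value to the $n$th term. It has determinant one, $\cT_n(z)1=u_n(z)$, and $\cT_n(z)i=iz^{-n}\psi_n(z^2)$. Set
\[
\cS_K=\{z\in\bbT:\|\cT_n(z)\|\leq K\text{ for all }n\}.
\]

\subsection{The second kind polynomials}

Our first lemma shows that, almost everywhere, boundedness of one solution of \eqref{urec} implies boundedness of all solutions. The bound on $\mathcal M_n$ in its proof is the one used in \cite[Theorem 3]{ALS}.

\begin{lemma}\label{second}
Almost every $z$ with $z^2\in\cS(\mu)$ belongs to $\bigcup_K\cS_K$.
\end{lemma}

\begin{proof}
We use the Jitomirskaya--Last inequalities for the unit circle \cite[Section 10.8]{OPUC2}. They imply that $\sum_{j<n}|\psi_j|^2\leq C\sum_{j<n}|\varphi_j|^2$ for all $n$, with $C$ depending on the point, wherever $(1+zf)/(1-zf)$ is radially bounded. This is the case almost everywhere.

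Let $z=e^{i\theta}$ be such that this inequality holds at $z^2$ and $z$ is a density point of $E=\{\sup_n|u_n|\leq K\}$ belonging to $E$. Write $\cT_j=\cT_j(z)$. Then $\sum_{j<n}\|\cT_j\|^2=O(n)$. Also $|\varphi_j\psi_j|\geq1$ because $\det\cT_j=1$, so the Cauchy--Schwarz inequality gives $\sum_{j<n}|u_j|^2\geq n/\sqrt C$.

Let $\mathcal J$ be the real $2\times2$ matrix of multiplication by $i$, and let $e$ be the vector $1$. Then
\[
\mathcal M_n(t):=\cT_n^{-1}\cT_n(e^{i(\theta+t/n)})=\prod_{j=n-1}^{0}\cT_j^{-1}e^{t\mathcal J/n}\cT_j.
\]
These matrices extend to entire functions of $t$ of norm at most $\exp((e^{|t|/n}-1)\sum_{j<n}\|\cT_j\|^2)$, so they form a normal family. Since $\cT_j^{-1}\mathcal J=\mathcal J\cT_j^{\top}$,
\[
\langle\mathcal M_n'(0)e,\mathcal Je\rangle=\frac1n\sum_{j<n}|u_j|^2\geq C^{-1/2}.
\]

Suppose $\|\cT_n\|\to\infty$ along a subsequence. Passing to a further subsequence, we have $\cT_n/\|\cT_n\|\to\mathcal R\neq0$ and $\mathcal M_n\to\mathcal M$. Every real $t$ is a limit of numbers $t_n$ with $e^{i(\theta+t_n/n)}\in E$, and for these $|\cT_n\mathcal M_n(t_n)e|\leq K$. Hence $\mathcal R\mathcal M(t)e=0$ for all real $t$. Thus $\mathcal R$ annihilates the independent vectors $e$ and $\mathcal M'(0)e$, a contradiction.
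\end{proof}

\subsection{An analytic recursion for the tails}

Fix $M$ and $c_0,\ldots,c_M$, and write $\|c\|^2=\sum|c_n|^2$. We will extend the tails of $\Real\sum c_ju_j$ into the disk. Define rational functions by $h_M=0$ and, for $n<M$,
\[
\tilde h_n=\Lambda_{\alpha_n}(h_{n+1}),\qquad h_n=z^2\tilde h_n,\qquad b_n=\frac{r_n}{1+\bar\alpha_nh_{n+1}}.
\]
Each $h_n$ vanishes at $0$ and maps $\overline\bbD$ into $\bbD$. For $h\in\bbD$ and $v\in\bbC$ let
\[
\cL_hv=v+h\bar v,\qquad Q(h,v)=\Real(\bar v\,\cL_hv),\qquad R_nv=\frac{v-\alpha_n\bar v}{r_n}.
\]
Then $(1-|h|)|v|\leq|\cL_hv|\leq2|v|$ and $Q(h,v)\geq(1-|h|)|v|^2$. Direct calculation gives
\begin{gather}
\cL_{\tilde h_n}R_n=b_n\cL_{h_{n+1}},\qquad|b_n|^2=\frac{1-|\tilde h_n|^2}{1-|h_{n+1}|^2},\label{id1}\\
Q(h,a+v)=Q(h,a)+Q(h,v)+2\Real(\bar a\,\cL_hv),\label{id2}\\
Q(\tilde h_n,R_nv)=Q(h_{n+1},v)-\Real\frac{\bar\alpha_n(\cL_{h_{n+1}}v)^2}{1+\bar\alpha_nh_{n+1}}.\label{id3}
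\end{gather}
For the last identity, use \eqref{id1} and $r_n\overline{R_nv}=(1+\bar\alpha_nh_{n+1})\bar v-\bar\alpha_n\cL_{h_{n+1}}v$.

Now define analytic functions $g_n$ and continuous functions $v_n$ on $\overline\bbD$ by
\[
g_M=c_M,\qquad g_n=c_n+h_n\bar c_n+zb_ng_{n+1},\qquad v_n=\cL_{h_n}^{-1}g_n.
\]
By \eqref{id1}, $\cL_{h_n}(v_n-c_n)=z\cL_{\tilde h_n}R_nv_{n+1}$. For $z\in\overline\bbD$, $x\in\bbT$, and $a\in\bbC$ we have
\[
z\cL_{\tilde h_n(z)}a-\cL_{h_n(z)}(xa)=(z-x)a+z\tilde h_n(z)(1-z\bar x)\bar a.
\]
Therefore
\begin{equation}\label{approx}
|v_n(z)-c_n-xR_nv_{n+1}(z)|\leq\frac{2|z-x|}{1-|h_n(z)|}\,|R_nv_{n+1}(z)|.
\end{equation}
In particular $v_n(x)=c_n+xR_nv_{n+1}(x)$ on $\bbT$. With respect to the pairing $\Real(vu)$, the map $xR_n$ is the transpose of the step \eqref{urec}. Hence
\begin{equation}\label{tails}
\Real\sum_{j=n}^Mc_ju_j(x)=\Real\big(v_n(x)u_n(x)\big).
\end{equation}

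For fixed $x\in\bbT$ introduce the norms $\|v\|_n=|\cL_{h_n(x)}v|/\sqrt{1-|h_n(x)|^2}$. By \eqref{id1}, $\|xR_nv\|_n=\|v\|_{n+1}$, while $\|v\|_M=|v|$. The product $(xR_n)\cdots(xR_{M-1})$ is the transpose of $\cT_M\cT_n^{-1}$, and the maximum of $\|v\|_n^2$ over $|v|=1$ is $(1+|h_n(x)|)/(1-|h_n(x)|)$. So for $x\in\cS_K$,
\begin{equation}\label{norms}
K^{-2}|v|\leq\|v\|_n\leq K^2|v|,\qquad1-|h_n(x)|\geq K^{-4}.
\end{equation}
Since $h_n$ is the Poisson integral of its boundary values, it follows that
\begin{equation}\label{inside}
1-|h_n(z)|\geq K^{-4}\omega(z,\cS_K),\qquad z\in\bbD.
\end{equation}

\subsection{Stopping the recursion}

Start $B$ at $z_0=0$ and write $H_n(t)=h_n(B_t)$. Given any cuts, set $G_M=c_M$ and define downward in $n$
\begin{gather*}
X_n=\cL_{H_n}^{-1}G_n,\qquad Y_n(t)=X_n(t\wedge\sigma_n),\qquad\tilde G_n=\cL_{H_n}Y_n,\\
G_{n-1}=c_{n-1}+H_{n-1}\bar c_{n-1}+B\,b_{n-1}(B)\,\tilde G_n.
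\end{gather*}
Thus $\tilde G_n$ equals $G_n$ until time $\sigma_n$, and afterward it equals $a+H_n\bar a$ with $a=X_n(\sigma_n)$. By induction, $G_n$ and $\tilde G_n$ are holomorphic martingales starting at $c_n$. The process $X_n$ involves only the cuts $\sigma_m$ with $m>n$. Put
\[
V_n(t)=\bbE\big[Q(H_n(T),X_n(T))\mid\cF_t\big]-Q(H_n(t),X_n(t)).
\]

Let $\tau$ be a stopping time and $a=X_n(\tau)$. For $t\geq\tau$, both $Q(H_n,a)$ and $\cL_{H_n}(X_n-a)=G_n-a-H_n\bar a$ are martingales. By \eqref{id2}, $Q(H_n,X_n-a)$ therefore differs from $Q(H_n,X_n)$ by a martingale, and
\begin{equation}\label{Vform}
V_n(\tau)=\bbE\big[Q(H_n(T),X_n(T)-X_n(\tau))\mid\cF_\tau\big]\geq0.
\end{equation}
It follows that $Q(H_n,X_n)$ is a submartingale, and hence so is $Q(H_n,X_n-a)$ after time $\tau$. Doob's inequality gives
\begin{equation}\label{doob}
\bbP\Big(\sup_{t\geq\tau}Q(H_n(t),X_n(t)-X_n(\tau))\geq y\ \Big|\ \cF_\tau\Big)\leq\frac{V_n(\tau)}{y},\qquad y>0.
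\end{equation}

The next lemma plays the role of Bessel's inequality. It needs no assumption on $\mu$ or on the cuts.

\begin{lemma}\label{bessel}
$\displaystyle\sum_{n=0}^M\bbE\big[V_n(\sigma_n);\,\sigma_n<\infty\big]\leq2\|c\|^2$.
\end{lemma}

\begin{proof}
Let $P_n=\bbE\,Q(H_n(T),X_n(T))$ and $\tilde P_n=\bbE\,Q(H_n(T),Y_n(T))\geq0$. Since $Q(H_n,X_n(\sigma_n))$ is a martingale after time $\sigma_n$, the $n$th term of the sum is $P_n-\tilde P_n$.

At time $T$ we have $X_n=c_n+xR_nY_{n+1}$ and $Q(x^2h,xv)=Q(h,v)$. So \eqref{id2} and \eqref{id3} give, at time $T$,
\[
Q(H_n,X_n)=Q(H_{n+1},Y_{n+1})+|c_n|^2+\Real\bigg[H_n\bar c_n^2+2\bar c_nBb_n(B)\tilde G_{n+1}-\frac{\bar\alpha_n\tilde G_{n+1}^2}{1+\bar\alpha_nH_{n+1}}\bigg].
\]
The expression in brackets is a holomorphic martingale with initial value $-\bar\alpha_nc_{n+1}^2$. Thus $P_n\leq\tilde P_{n+1}+|c_n|^2+|c_{n+1}|^2$ for $n<M$, and $P_M=|c_M|^2$. Summing over $n$ proves the lemma.
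\end{proof}

\subsection{The maximal inequality}

\begin{prop}\label{maximal}
For every $K\geq1$ and $\epsilon_0\in(0,1)$ there is a constant $C$ such that, for all $M$, $c$, and $\lambda>0$,
\[
\Big|\Big\{x\in\cS_K:\max_{n\leq M}\Big|\Real\sum_{j=n}^Mc_ju_j(x)\Big|>2K^3\lambda\Big\}\Big|\leq2\epsilon_0+\frac{C\|c\|^2}{\lambda^2}.
\]
\end{prop}

\begin{proof}
Constants denoted by $C$ depend only on $K$ and $\epsilon_0$. We may assume $\lambda=1$ and $K^2\|c\|\leq1$. By \eqref{tails} and \eqref{norms}, it suffices to estimate the measure of
\[
\cB=\{x\in\cS_K:\max_n\|v_n(x)\|_n>2\}.
\]
For $x\in\cB$ let $N$ be the \textit{largest} $n$ with $\|v_n(x)\|_n>2$, and put $N=0$ elsewhere.

Let $\kappa=T\wedge\inf\{t:\omega(B_t,\cS_K)<\epsilon_0\}$ and $\delta=\epsilon_0K^{-4}$. Then $\bbP(x\in\cS_K,\ \kappa<T)\leq\epsilon_0$. If $\kappa>0$, then \eqref{inside} gives $1-|H_n(t)|\geq\delta$ for all $n$ and all $t\leq\kappa$.

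Choose $\Gamma\geq\max\{8,1/\epsilon_0,12K^4/\delta\}$ with $\Gamma\geq C_1\log\Gamma$, and put $\eta=1/(C_1\log\Gamma)$. We apply Theorem \ref{chain} with $d(v,v')=K^2|v-v'|$ and $\kappa_k=\kappa$. At level $k$ we run the selection rule on $[s_k,\kappa)$ with the processes $V_n$ above, with $A=A_k$, and with
\[
\gamma=\gamma_k:=\sqrt\delta\,\eta_k/(4K^2).
\]
Let $X_n^k$ be the resulting processes. Lemma \ref{bessel} and \eqref{rule} give (i) with $\epsilon=C\|c\|^2$. If $d(X_n^k(t),X_n^k(\tau))\geq\eta_k/2$ for some $t\in[\tau,\kappa]$, then the supremum in \eqref{doob} is at least $4\gamma_k^2$. So \eqref{doob} and \eqref{rule} give (ii).

Next we compare $X_n^k$ with $v_n(B)$, omitting the superscript $k$. Let
\[
Z_k=\sum_m\sup_tQ\big(H_m(t),X_m(t)-Y_m(t)\big)^{1/2}.
\]
Integrating \eqref{doob}, and then using \eqref{rule} and Lemma \ref{bessel}, we obtain
\[
\bbE Z_k\leq2\sum_m\bbE\big[V_m(\sigma_m)^{1/2};\,\sigma_m<\infty\big]\leq4\|c\|^2/\gamma_k.
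\]
Subtracting the recursions for $g_n$ and $G_n$ gives
\[
g_n(B)-G_n=\sum_{m>n}B^{m-n}(b_n\cdots b_{m-1})(B)\,\cL_{H_m}(X_m-Y_m).
\]
By \eqref{id1} and $|h_j|\leq|\tilde h_j|$, we have $|b_n\cdots b_{m-1}|^2\leq(1-|h_m|^2)^{-1}$. At time $t$ only the terms with $\sigma_m\leq t$ contribute. Hence, if $\kappa=T$, then \eqref{far} yields
\begin{equation}\label{compare}
d(v_n(B_t),X_n^k(t))\leq2K^2\delta^{-2}e^{-A_k/2}Z_k,\qquad t\leq\theta_n^k.
\end{equation}
The endpoint $t=\theta_n^k$ is included by continuity, since the left side vanishes at $t=0$.

Let $\Omega$ be the event that $x\in\cB$, $\kappa=T$, and the right side of \eqref{compare} is at most $\eta_k$ for every $k$. By Markov's inequality,
\[
|\cB|\leq\bbP(\Omega)+\epsilon_0+C\|c\|^2\sum_k4^ke^{-A_k/2}.
\]
On $\Omega$ put $D_n(t)=\|v_n(B_t)-v_n(x)\|_n$. Condition (iii) follows from \eqref{norms} and \eqref{compare}. Condition (iv) holds because $v_N(0)=c_N$ and $\|c_N\|_N\leq1$.

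It remains to check (v). Put $\beta=2K^4\delta^{-1}|B_t-x|$. Since $xR_n$ is an isometry from $\|\cdot\|_{n+1}$ to $\|\cdot\|_n$, \eqref{approx} and \eqref{norms} show that for $n\geq N$
\[
|D_n(t)-D_{n+1}(t)|\leq\beta\|v_{n+1}(B_t)\|_{n+1}\leq\beta(D_{n+1}(t)+2).
\]
The last step uses the maximality of $N$. Under the hypotheses of (v) we have $(m-N)\beta\leq1/6$. So the numbers $D_n(t)+2$ with $N\leq n\leq m$ lie within a factor of $2$ of one another, and hence all are at most $6$. Therefore
\[
|D_N(t)-D_m(t)|\leq6(m-N)\beta\leq\Gamma(m-N)|B_t-x|.
\]
Theorem \ref{chain} now gives $\bbP(\Omega)\leq C\|c\|^2+\epsilon_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{maximal} to the sequence $(0,\ldots,0,c_{n_0},\ldots,c_M)$, and note that every block sum is a difference of two tails. Let $M\to\infty$, then $n_0\to\infty$, and then $\epsilon_0\to0$. Since $\lambda$ is arbitrary, $\Real\sum c_nu_n$ satisfies the Cauchy criterion almost everywhere on $\cS_K$. Replacing $c$ by $ic$ handles the imaginary part. Lemma \ref{second} now gives (i).

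Orthonormalizing $1,z,z^{-1},z^2,z^{-2},\ldots$ produces the CMV basis
\[
\chi_{2n}=z^{-n}\varphi_{2n}^*,\qquad\chi_{2n-1}=z^{1-n}\varphi_{2n-1}
\]
of $L^2(\mu)$ (see \cite[Section 4.2]{OPUC1}), and $S_ng$ is a partial sum of the expansion of $g$ in this basis. On $\bbT$ we have $\chi_{2n}(z^2)=\overline{u_{2n}(z)}$ and $\chi_{2n-1}(z^2)=zu_{2n-1}(z)$. Applying (i) to the even and odd terms separately shows that $S_ng$ converges almost everywhere on $\cS(\mu)$. A subsequence converges to $g$ at $\mu$-almost every point, and $w>0$ almost everywhere on $\cS(\mu)$. So the limit is $g$.
\end{proof}

\section{The Szeg\H{o} Condition}\label{szegosec}

To apply Theorem \ref{main} to a measure given by its weight, we need to know that $\cS(\mu)$ is large. For measures in the Szeg\H{o} class, this is the boundedness part of the nonlinear Carleson problem (see \cite{MTT,BD}). Poltoratski \cite{Pol} published a solution for Dirac operators. An error was later found in it and a revised proof has been posted (see the account in \cite{BN}, and also \cite{Pol2}). We need a local statement on the circle, so we derive one from Theorem \ref{chain}, independently of those papers.

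\begin{theorem}\label{szego}
Suppose $\log w$ is integrable on an arc $J$. Then almost every point of $J$ belongs to $\cS(\mu)$. Consequently, $S_ng\to g$ almost everywhere on $J$ for every $g\in L^2(\mu)$.
\end{theorem}

\noindent\textit{Remark.} Nothing is assumed about the singular part of $\mu$ or about $\mu$ outside of $J$.

\smallskip

We may assume that $J$ is a proper open arc. Let $U(a)=-\log(1-|a|^2)$. Since $\log|1-zf|\in L^1(\bbT)$, the case $n=0$ of \eqref{khr} shows that $U(f)\in L^1(J)$. In particular $|f_n|<1$ almost everywhere on $J$ for each $n$. By Rakhmanov's lemma and the Schur recursion,
\begin{equation}\label{apriori}
\sup_nd_H(f_n(z),0)\leq\sup_nd_H(\alpha_n,0)+d_H(z,0)<\infty,\qquad z\in\bbD.
\end{equation}

Let $q(z)=2\omega(z,\bbT\setminus J)$. The domain $\{q<1\}$ is bounded by $J$ and the hyperbolic geodesic joining its endpoints. Start $B$ at a point $z_0$ of this domain, and let $\zeta\leq T$ be the exit time from it. Then $\bbP(\zeta<T\mid\cF_t)=q(B_t)$ for $t<\zeta$. Define
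\[
\cH(z_0)=\bbE\,U(f(B_\zeta))-U(f(z_0)).
\]
We claim that for almost every $x_0\in J$,
\begin{equation}\label{Hzero}
\cH(z_0)\to0\qquad\text{as }z_0\to x_0\text{ radially}.
\end{equation}
Indeed, $\cH\geq0$ by Jensen's inequality. The contribution of $J$ to the expectation is at most the Poisson integral of $U(f)1_J$, which tends to $U(f(x_0))$. On the geodesic, $U(f(z))\leq C-\log(1-|z|)$ by \eqref{apriori}, and this is integrable with respect to arclength. Our domain is a M\"obius image of a quadrant, so the density of harmonic measure on the geodesic tends to zero uniformly as $z_0\to x_0$. This proves \eqref{Hzero}.

For $n\leq m$, let $\Lambda_{n,m}(z;\cdot)$ be the composition of the maps $a\mapsto\Lambda_{\alpha_j}(za)$ for $n\leq j<m$, ordered so that $f_n(z)=\Lambda_{n,m}(z;f_m(z))$. Then
\begin{equation}\label{weyl}
\rho(\Lambda_{n,m}(z;a),\Lambda_{n,m}(z;a'))\leq2|z|^{m-n},\qquad z,a,a'\in\bbD.
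\end{equation}
To see this for $n<m$ and $z\neq0$, note that each factor has hyperbolic derivative at most $|z|$. The composition is a M\"obius map of $\overline\bbD$ into $\bbD$. Up to automorphisms on both sides it is therefore $a\mapsto Ra$, with $0<R\leq|z|^{m-n}$.

Fix $M$. Given cuts with values in $[0,\zeta)\cup\{\infty\}$, define holomorphic martingales by
\[
X_M(t)=f_M(B_{t\wedge\zeta}),\qquad Y_n(t)=X_n(t\wedge\sigma_n),\qquad X_{n-1}(t)=\Lambda_{\alpha_{n-1}}(B_{t\wedge\zeta}Y_n(t)).
\]
They take values in $\bbD$ almost surely. The next lemma is the analog of Lemma \ref{bessel}. Bessonov and Denisov \cite[Section 2]{BD} showed that replacing a Schur iterate by its value at a point splits the entropy at that point exactly. The lemma is a local, stopping time version of their identity.

\begin{lemma}\label{bessel2}
We have
\[
\sum_{n=0}^M\bbE\,\rho(X_n(\zeta),Y_n(\zeta))^2\leq\cH(z_0)+3\sum_{n=0}^M\bbP(\sigma_n<\infty,\ \zeta<T).
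\]
\end{lemma}

\begin{proof}
Let $Z_n=\Lambda_{0,n}(B_\zeta;X_n(\zeta))$ and $Z_{-1}=Y_0(\zeta)$. Then $Z_M=f(B_\zeta)$ and $Z_{n-1}=\Lambda_{0,n}(B_\zeta;Y_n(\zeta))$. In particular $Z_n=Z_{n-1}$ if $\sigma_n=\infty$.

On $\{\sigma_n<\infty\}$ put $a=X_n(\sigma_n)$ and $v(t)=\Lambda_{-a}(X_n(t))$. After time $\sigma_n$, this is a holomorphic martingale starting at $0$, and $|v|=\rho(X_n,Y_n)$. Multiplying the matrices of the M\"obius maps gives
\[
\Lambda_{0,n}(z;\Lambda_a(v))=\frac{p_1(z)v+p_2(z)}{p_3(z)v+p_4(z)}
\]
with polynomials $p_j$, where the denominator does not vanish for $|z|,|v|\leq1$. Hence $\beta=p_3/p_4$ is analytic with $|\beta|<1$ on $\overline\bbD$. Let $P(v)=|p_3v+p_4|^2-|p_1v+p_2|^2$. With $z=B_\zeta$ and $v=v(\zeta)$,
\[
U(Z_n)-U(Z_{n-1})=\log|1+\beta(z)v|^2-\log\frac{P(v)}{P(0)}.
\]

The ratio $P(v)/P(0)$ is unchanged if our map is followed by an automorphism of $\bbD$. To estimate it at a given $z$, we may therefore assume $p_2(z)=0$. It is then at most $4$, and it equals $1-|v|^2$ when $|z|=1$, because the map is then a rotation. Thus on $\{\sigma_n<\infty\}$,
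\[
U(Z_n)-U(Z_{n-1})\geq\log|1+\beta(B_\zeta)v(\zeta)|^2+|v(\zeta)|^2-3\cdot1_{\{\zeta<T\}}.
\]
Given $\cF_{\sigma_n}$, the process $\log(1+\beta(B)v)$ is a holomorphic martingale starting at $0$ whose imaginary part is bounded by $\pi/2$. Its real part has the same variance as its imaginary part, so the first term on the right is integrable and has mean zero. By downward induction, every $U(Z_n)$ is integrable. We now take expectations, sum over $n$, and use $\bbE\,U(Z_{-1})\geq U(f(z_0))$, which is Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{szego}]
We apply Theorem \ref{chain} with $d=d_H$ and
\[
\lambda=1+\sup_nd_H(f_n(z_0),0),\qquad\Gamma=16e^{8\lambda}/\eta.
\]
Here $\eta\leq1$ is an absolute constant, so small that $C_1\eta\log\Gamma\leq\lambda$ for every $\lambda\geq1$. At level $k$ let
\[
\gamma_k=\eta_k/6,\qquad\kappa_k=\zeta\wedge\inf\{t\geq s_k:q(B_t)>\gamma_k^2/10\}.
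\]
Run the selection rule on $[s_k,\kappa_k)$ with $\gamma=\gamma_k$, $A=A_k$, and
\[
V_n(t)=\bbE\big[\rho(X_n(\zeta),a)^2\mid\cF_t\big]\Big|_{a=X_n(t)}.
\]
This process is continuous, because the conditional expectation is continuous in $t$ and Lipschitz in $a$ with respect to $\rho$.

Each cut satisfies $\bbP(\sigma_n<\infty,\ \zeta<T)\leq\gamma_k^2\,\bbP(\sigma_n<\infty)/10$. So Lemma \ref{bessel2} and \eqref{rule} give $\gamma_k^2\sum_n\bbP(\sigma_n<\infty)\leq2\cH(z_0)$, which is (i) with $\epsilon=72\cH(z_0)/\eta^2$. If $d_H(X_n(t),X_n(\tau))\geq\eta_k/2$, then $|\Lambda_{-X_n(\tau)}(X_n(t))|\geq2\gamma_k$. Thus Doob's inequality and \eqref{rule} give (ii).

Let
\[
\cB_M=\Big\{x\in J:\max_{n\leq M}d_H(f_n(x),f_n(z_0))>\lambda\Big\}.
\]
For $x\in\cB_M$ let $N$ be the largest $n\leq M$ for which this distance exceeds $\lambda$, and put $N=0$ elsewhere. Let $\Omega$ be the event that $x\in\cB_M$ and $\kappa_k=T$ for all $k$. On $\Omega$ put $D_n(t)=d_H(f_n(B_t),f_n(x))$. Condition (iv) is clear.

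For (iii), let $t<\theta_n^k$, and let $m>n$ be the least index with $\sigma_m^k\leq t$. If there is none, then $X_n^k(t)=f_n(B_t)$. Otherwise $X_n^k(t)=\Lambda_{n,m}(B_t;Y_m(t))$, so \eqref{weyl} and \eqref{far} give
\[
\rho(X_n^k(t),f_n(B_t))\leq2e^{-A_k/2}\leq\eta_k/4.
\]
Hence the $d_H$-distance is at most $\eta_k$, and (iii) follows by continuity.

For (v), write $z=B_t$ and $D_j=D_j(t)$, and let $N<j\leq m$. The maximality of $N$ gives $d_H(f_j(x),0)\leq2\lambda$. With $a=f_j(z)$ and $a'=za/x$, the Schur recursion gives
\[
D_j=d_H(a,f_j(x)),\qquad D_{j-1}=d_H(a',f_j(x)).
\]
If either of these is at most $2\lambda$, then $|a'|\leq\tanh4\lambda\leq1-e^{-8\lambda}$. Since $|z-x|\leq1/\Gamma$, it follows that $1-|a|\geq e^{-8\lambda}/2$, and so
\[
|D_j-D_{j-1}|\leq d_H(a,a')\leq2e^{8\lambda}|z-x|\leq\Gamma|z-x|.
\]
At most $m-N$ such errors occur, and their total is at most $1\leq\lambda$. Induction from whichever of $D_N$ and $D_m$ is at most $\lambda$ now proves (v).

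Theorem \ref{chain} therefore gives, with an absolute constant $C$,
\begin{equation}\label{final}
\omega(z_0,\cB_M)\leq C\cH(z_0)+\tfrac18+\bbP(\kappa_k<T\text{ for some }k).
\end{equation}

We show that the last term, which does not depend on $M$, tends to $0$ with $q_0=q(z_0)$. Let $W$ be the image of $B$ under the automorphism that sends $z_0$ to $0$ and sends $\bbT\setminus J$ to an arc centered at $-1$. That arc has measure $q_0/2$. Put
\[
\Delta=\min_{t\leq T}|W_t+1|,\qquad\Xi=\sup_k4^k\sup_{s_k\leq t\leq T}(1-|W_t|).
\]
The joint law of $\Delta$ and $\Xi$ does not depend on $z_0$, and $\Delta>0$ almost surely. Since $1-|W|$ is a nonnegative supermartingale, it exceeds $4^{-k}$ after time $s_k$ with probability at most $2^{-k}$. So $\Xi<\infty$ almost surely, by the Borel--Cantelli lemma. If $\Delta\geq\pi q_0$, then the Poisson formula gives $q(B_t)\leq8q_04^{-k}\Xi/\Delta^2$ for all $t\geq s_k$. Thus every $\kappa_k$ equals $T$ if in addition $8q_0\Xi/\Delta^2\leq\eta^2/360$. These two conditions hold with probability tending to $1$ as $q_0\to0$.

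Finally, let $E=\{x\in J:\sup_n|f_n(x)|=1\}$. Up to a null set, $E$ is contained in the increasing union of the sets $\cB_M$. By \eqref{final} and \eqref{Hzero}, we have $\limsup\omega(z_0,E)\leq1/8$ as $z_0\to x_0$ radially, for almost every $x_0\in J$. By Fatou's theorem, the limit is $1$ for almost every $x_0\in E$. Hence $|E|=0$, and \eqref{khr} shows that $\sup_n|\varphi_n|<\infty$ almost everywhere on $J$. The last assertion follows from Theorem \ref{main}.
\end{proof}

\section{Simple Applications of Theorem \ref{main}}\label{simple}

Our first application is the version of our results for the real line.

\begin{corollary}\label{line}
Let $\nu$ be a probability measure on $\bbR$ with compact and infinite support, let $\{p_n\}$ be its orthonormal polynomials, and let $g\in L^2(\nu)$. Then
\[
\lim_{n\to\infty}\sum_{j=0}^np_j(t)\int gp_j\,d\nu=g(t)
\]
for almost every $t$ such that $\sup_n|p_n(t)|<\infty$. The same is true for almost every $t$ in any interval on which $\log\nu'$ is integrable.
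\end{corollary}

\begin{proof}
Rescale so that $\nu$ is supported in $[-2,2]$. Let $\mu$ be the conjugation invariant measure on $\bbT$ whose image under $z\mapsto z+1/z$ is $\nu$. Laurent polynomials that are odd under $z\mapsto1/z$ are orthogonal to even functions. Hence $S_n$, applied to $g(z+1/z)$, gives the partial sum above. Since $w(e^{i\theta})=2\pi|\sin\theta|\,\nu'(2\cos\theta)$, the second claim follows from Theorem \ref{szego}.

For the first claim, note that the $\alpha_n$ are real. Szeg\H{o}'s formula \cite[Section 13.1]{OPUC2} and \eqref{urec} give, for $n\geq1$ and $t=z^2+z^{-2}$,
\[
p_n(t)=\sqrt{\frac{2}{1-\alpha_{2n-1}}}\,\Real u_{2n}(z)=\sqrt{\frac{2}{1+\alpha_{2n-1}}}\,\Real\big(zu_{2n-1}(z)\big).
\]
Both square roots are at least $1$. Also $z^2u_{2n}=r_{2n}zu_{2n+1}+\alpha_{2n}\overline{u_{2n}}$ by \eqref{urec}. So if $p_n(t)$ is bounded, then $\Real u_{2n}$ and $\Real(z^2u_{2n})$ are bounded. Hence $\varphi_{2n}(z^2)$ is bounded, provided $z^2\neq\pm1$.

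We may assume that this happens on a set of positive measure. Then $w>0$ almost everywhere on that set, so $\inf r_n>0$ by Rakhmanov's lemma, and $\varphi_{2n+1}(z^2)$ is bounded as well. Now Theorem \ref{main} applies.
\end{proof}

As a second application, we return to periodic Verblunsky coefficients. The next result includes all of the measures for which universality is proved in \cite{Simanek}.

\begin{corollary}\label{periodic}
Let $\mu_{\mathrm{per}}$ have periodic Verblunsky coefficients, and let $\mu=v\mu_{\mathrm{per}}+\mu_0$ be a probability measure, where $v\geq0$ and $\mu_0$ is any positive measure. If $\log v$ is locally integrable in the interior of the bands, then $S_ng\to g$ almost everywhere on the bands for every $g\in L^2(\mu)$.
\end{corollary}

\begin{proof}
Apart from finitely many points, the weight of $\mu_{\mathrm{per}}$ is continuous and positive on the bands \cite[Section 11.3]{OPUC2}. So Theorem \ref{szego} applies to a family of arcs that covers almost all of the bands.
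\end{proof}

Finally, the hypothesis can be placed on the recursion coefficients. Suppose the Jacobi parameters of $\nu$ differ by an $\ell^2$ sequence from constant ones, or from periodic ones with all gaps open. Then $\log\nu'$ is locally integrable in the interior of the bands, by \cite{KS} and \cite[Theorem 1.4]{DKS}. By Corollary \ref{line}, the eigenfunction expansion of every vector in $\ell^2$ converges at almost every energy in the essential spectrum.

\begin{thebibliography}{99}

\bibitem{Alexits} G. Alexits, \textit{Convergence Problems of Orthogonal Series}, Pergamon Press, 1961.

\bibitem{ALS} A. Avila, Y. Last, and B. Simon, \textit{Bulk universality and clock spacing of zeros for ergodic Jacobi matrices with absolutely continuous spectrum}, Anal. PDE 3 (2010), 81--108.

\bibitem{BD} R. Bessonov and S. Denisov, \textit{Zero sets, entropy, and pointwise asymptotics of orthogonal polynomials}, J. Funct. Anal. 280 (2021), 109002.

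\bibitem{BN} R. Bessonov and A. Nicolau, \textit{From local to global asymptotic behaviour of orthogonal polynomials}, arXiv:2606.04640.

\bibitem{Carleson} L. Carleson, \textit{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

\bibitem{DKS} D. Damanik, R. Killip, and B. Simon, \textit{Perturbations of orthogonal polynomials with periodic recursion coefficients}, Ann. of Math. 171 (2010), 1931--2010.

\bibitem{Den} S. Denisov, \textit{Pointwise behavior of $SU(1,1)$ nonlinear Fourier transform}, arXiv:2605.25108.

\bibitem{Durrett} R. Durrett, \textit{Brownian Motion and Martingales in Analysis}, Wadsworth, 1984.

\bibitem{ELS} B. Eichinger, M. Luki\'c, and B. Simanek, \textit{An approach to universality using Weyl $m$-functions}, arXiv:2108.01629.

\bibitem{Khr} S. Khrushchev, \textit{Schur's algorithm, orthogonal polynomials, and convergence of Wall's continued fractions in $L^2(\bbT)$}, J. Approx. Theory 108 (2001), 161--248.

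\bibitem{KS} R. Killip and B. Simon, \textit{Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. 158 (2003), 253--321.

\bibitem{LT} M. Lacey and C. Thiele, \textit{A proof of boundedness of the Carleson operator}, Math. Res. Lett. 7 (2000), 361--370.

\bibitem{MN} A. M\'at\'e and P. Nevai, \textit{Bernstein's inequality in $L^p$ for $0<p<1$ and $(C,1)$ bounds for orthogonal polynomials}, Ann. of Math. 111 (1980), 145--154.

\bibitem{MNT} A. M\'at\'e, P. Nevai, and V. Totik, \textit{Szeg\H{o}'s extremum problem on the unit circle}, Ann. of Math. 134 (1991), 433--453.

\bibitem{MTT} C. Muscalu, T. Tao, and C. Thiele, \textit{A Carleson theorem for a Cantor group model of the scattering transform}, Nonlinearity 16 (2003), 219--246.

\bibitem{Pol} A. Poltoratski, \textit{Pointwise convergence of the non-linear Fourier transform}, Ann. of Math. 199 (2024); revised version, arXiv:2103.13349.

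\bibitem{Pol2} A. Poltoratski, \textit{A maximal estimate for the non-linear Fourier transform}, arXiv:2608.24606.

\bibitem{Simanek} B. Simanek, \textit{Applications of a new formula for OPUC with periodic Verblunsky coefficients}, arXiv preprint, 2018.

\bibitem{OPUC1} B. Simon, \textit{Orthogonal Polynomials on the Unit Circle, Part 1: Classical Theory}, American Mathematical Society, 2005.

\bibitem{OPUC2} B. Simon, \textit{Orthogonal Polynomials on the Unit Circle, Part 2: Spectral Theory}, American Mathematical Society, 2005.

\bibitem{Szego} G. Szeg\H{o}, \textit{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.

\bibitem{Var} N. Th. Varopoulos, \textit{The Helson--Szeg\H{o} theorem and $A_p$-functions for Brownian motion and several variables}, J. Funct. Anal. 39 (1980), 85--121.

\end{thebibliography}

\end{document}
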